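\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathscr Q}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Calabi's Hexagon and the Least Area of Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calabi asked for the Riemannian metric of least area on a hexagon whose opposite sides are at distance at least one, taking the metric to have the symmetries of the hexagon. Naseer and Zwiebach extended the problem to $2n$-gons and studied it numerically. We solve it for every $n$. The least area is $2n/((n-2)\pi+4)$, which runs from Besicovitch's constant $1$ for the square to Pu's constant $2/\pi$ for the projective plane. The extremal metric is unique, and consists of a cap of revolution and $2n$ flat corners.

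Without any symmetry the infimum is zero for $n\geqslant3$. For hexagons and octagons we prove that central symmetry alone gives the sharp bounds $6/(\pi+4)$ and $4/(\pi+2)$. As an application, we find the minimal-area metric of the genus three Riemann surface $y^2=x^8+14x^4+1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A Riemannian square whose opposite sides are at distance at least $1$ has area at least $1$. This is Besicovitch's inequality \cite{Bes}. In the extremal case two bands of shortest curves cover the square and meet at right angles. At the other end stands Pu's inequality \cite{Pu} for the projective plane, where shortest curves pass through every point in every direction.

The metrics of least area and given systole on surfaces of higher genus are expected to lie in between. Calabi \cite{Cal} showed that such a metric is flat where exactly two bands of shortest curves cross. Where three bands cross he arrived at a nonlinear equation with a free boundary, later studied by Bryant \cite{Bry}. Crossing bands are also the main obstacle to finding the minimal-area metrics of closed string field theory \cite{Zw,HZ}. Calabi's model problem for three bands is the case $n=3$ of the following question. The general case was posed by Naseer and Zwiebach \cite{NZ}.

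\medskip
\noindent\begin{tabular}{|p{0.94\textwidth}|}
\hline
\begin{question}[Calabi, Naseer--Zwiebach]\label{MainQuestion}
Which Riemannian metric on a regular $2n$-gon has the least area, subject to the condition that every curve joining two opposite sides has length at least $1$?
\end{question}\\
\hline
\end{tabular}
\medskip

In both \cite{Cal} and \cite{NZ} the extremal metric is assumed to be unique, and hence to have dihedral symmetry. Naseer and Zwiebach reduced the symmetric problem to a convex program. They obtained the numerical value $0.840$ for the hexagon, and found evidence that the metrics approach a hemisphere as $n\to\infty$. To our knowledge, neither the exact area nor the metric was known for any $n\geqslant3$.

The closest exact result is Tamburelli's recent solution \cite{Tam} of Strebel's problem on the Swiss cross. It concerns two bands in a fixed conformal class; see Remark \ref{Credit}.

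\subsection{Polygons and Admissible Metrics}
By the uniformization theorem, every smooth Riemannian metric on a closed polygon is a conformal metric on a disc with marked boundary points. We work in the following larger class.

\begin{definition}
A \textit{$2n$-gon} is a closed Jordan domain in $\C$ whose boundary is divided by $2n$ vertices into consecutive closed arcs $E_k$, $k\in\Z/2n\Z$, called sides. A \textit{crossing} is a curve from some side $E_k$ to the opposite side $E_{k+n}$ which, apart from its endpoints, lies in the interior and is locally rectifiable. A Borel density $\tau\geqslant0$ is \textit{admissible} if $\int_\gamma\tau\,|dz|\geqslant1$ for every crossing $\gamma$. We write $\area(\tau)=\int\tau^2\,dx\,dy$.
\end{definition}

\begin{definition}
A $2n$-gon is \textit{regular} if some conformal automorphism takes each $E_k$ to $E_{k+1}$. It is \textit{centrally symmetric} if some conformal automorphism takes each $E_k$ to $E_{k+n}$.
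\end{definition}

Such an automorphism has finite order, so a suitable Riemann map turns it into a rotation of the unit disc $\D$. Thus the vertices of a regular polygon can be taken equally spaced on $\partial\D$, and those of a centrally symmetric polygon in antipodal pairs. A Riemannian metric that is invariant under rotation by $\pi/n$, respectively by $\pi$, gives a polygon of the first, respectively the second, kind. No symmetry will be required of $\tau$.

\subsection{The Extremal Metric}
Fix $n\geqslant2$ and put
\[
L=(n-2)\pi+4 .
\]
All regular $2n$-gons are conformally equivalent. The model that suits the problem is
\begin{equation}\label{Model}
P=P_n=\big\{z\in\C:\ |\re z^{n/2}|\leqslant1,\ \ |\im z^{n/2}|\leqslant1\big\},
\end{equation}
with vertices $V_k=2^{1/n}e^{(2k+1)\pi i/2n}$. The choice of square root is immaterial. The side $E_k$ runs from $V_{k-1}$ to $V_k$ and touches the unit circle at $e^{k\pi i/n}$. The set $P\setminus\overline{\D}$ has $2n$ components, which we call \textit{corners}.

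On $\overline\D$ we use the polar angle $\phi$ and the radial parameter $s\in[0,\pi/2]$ given by
\begin{equation}\label{Radial}
|z|^n=\sin^2s\,\tan^{n-2}(s/2).
\end{equation}
Define $g=\rho^2|dz|^2$, where
\begin{equation}\label{Density}
\rho(z)=\begin{cases} n\sin s/|z| & \text{for } |z|\leqslant1,\\[2pt] n\,|z|^{n/2-1} & \text{for } |z|\geqslant1.\end{cases}
\end{equation}
With $\rho(0)=2^{1-2/n}n$, this density is continuous and positive on $\C$. Logarithmic differentiation of \eqref{Radial} shows that
\begin{equation}\label{Cap}
g=(n-2+2\cos s)^2\,ds^2+n^2\sin^2s\,d\phi^2\qquad\text{in }\D .
\end{equation}
Outside $\D$ we have $g=|dZ|^2$ with $Z=2z^{n/2}$. Each corner is therefore a flat square of side $2$ with a quarter disc of radius $2$ removed.

\begin{theorem}[Regular Polygons]\label{Regular}
Let $n\geqslant2$. The density $\rho/L$ is admissible on $P_n$ and has area $2n/L$. Every admissible density $\tau$ on $P_n$ satisfies
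\begin{equation}\label{MainInequality}
\area(\tau)\;\geqslant\;\frac{2n}{(n-2)\pi+4}\;+\;\int_{P_n}\Big(\tau-\frac\rho L\Big)^2dx\,dy .
\end{equation}
In particular, Calabi's hexagon has area $6/(\pi+4)=0.84014\ldots$
\end{theorem}

This answers Question \ref{MainQuestion} under the symmetry assumed in \cite{Cal,NZ}. It also determines the free boundary, which is a circle.

\begin{corollary}[Shape of the Extremal]\label{Shape}
Let $n\geqslant3$.
\begin{itemize}
\item[(a)] Shortest crossings for all $n$ pairs of sides pass through each point of $\D$. There the curvature is positive, and its integral is $2\pi$.
\item[(b)] The corners are flat. Each is met by shortest crossings for exactly two pairs of sides.
\item[(c)] As $n\to\infty$, the metric $g/L^2$ on $\D$ converges, in the coordinates $(s,\phi)$, to the hemisphere of radius $1/\pi$. The total area of the corners in this metric tends to $0$.
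\end{itemize}
\end{corollary}

Parts (a) and (c) confirm predictions of \cite{NZ}. The computations there also suggested, for $n\geqslant4$, thin regions covered by an intermediate number of bands. By (a) and (b) no such open region exists.

\subsection{Centrally Symmetric Polygons}
The symmetry in Question \ref{MainQuestion} cannot be deduced from uniqueness, because the unrestricted problem has no solution.

\begin{proposition}[Collapse]\label{Collapse}
For every $n\geqslant3$ there are $2n$-gons with admissible metrics of arbitrarily small area.
\end{proposition}

Some hypothesis is therefore needed. For hexagons and octagons the half-turn is enough.

\begin{theorem}[Centrally Symmetric Polygons]\label{Central}
Let $\tau$ be an admissible density on a centrally symmetric hexagon or octagon. Then
\[
\area(\tau)\geqslant\frac{6}{\pi+4}\qquad\text{or}\qquad\area(\tau)\geqslant\frac{4}{\pi+2},
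\]
respectively. Equality holds if and only if the polygon is regular and $\tau$ corresponds almost everywhere to $\rho/L$.
\end{theorem}

Here the conformal class varies, and the problem is no longer convex. We give the $n$ bands unequal weights, and let the resulting Hopf differential determine a quasiconformal change of variables. A degree argument then selects weights that fit the given polygon. Only Lemma \ref{Concavity} uses the restriction $n\leqslant4$, and we do not settle the remaining cases.

\begin{question}
Does the bound $2n/((n-2)\pi+4)$ hold for all centrally symmetric $2n$-gons when $n\geqslant5$?
\end{question}

\subsection{A Closed Surface}
Calabi's hexagon does occur in a closed minimal-area problem. Let $\sys(\tau)$ denote the infimum of the lengths of noncontractible loops in a conformal metric $\tau$.

\begin{theorem}[Genus Three]\label{Closed}
Every conformal metric $\tau$ of finite positive area on the compact Riemann surface $y^2=x^8+14x^4+1$ satisfies
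\[
\area(\tau)\geqslant\frac{12}{\pi+4}\,\sys(\tau)^2 .
\]
Up to scale and null sets, equality holds for exactly one metric. It is glued from eight copies of $(P_3,g)$.
\end{theorem}

\begin{remark}\label{Credit}
Several ingredients are borrowed. We prove minimality within a conformal class by Beurling's criterion \cite[Ch.~4]{Ahl}; see \cite{Bav} for its use with systoles and \cite{HZ} for its formulation as a sum rule for bands. The metric \eqref{Cap} belongs to the classical family of Tannery metrics \cite[Ch.~4]{Besse}.

A cap of revolution with flat attachments already appears in \cite{Tam}. In fact, for $n=4$ our cap is Tamburelli's dome up to scale, though it now carries four bands instead of two. Extending a distance function over the flat parts by the polar angle, as in \eqref{Outside} below, is also done there.

The partial fraction expansion in Section \ref{SumSection} describes a Clark measure \cite{Cla}. The computation in Lemma \ref{LengthArea} is a weighted form of the usual combination of inner variations with the length-area method; compare \cite{RS,IO}.
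\end{remark}

\section{Symmetric versus Arbitrary Polygons}

We begin with the example that proves Proposition \ref{Collapse}. Take a Euclidean equilateral triangle of side $\varepsilon$, and attach to each of its sides a rectangular leg of width $\varepsilon$ and length $1$. The area is $3\varepsilon+\frac{\sqrt3}{4}\varepsilon^2$. The boundary consists of three tips of length $\varepsilon$, alternating with three arcs of length $2$.

Name the long arcs, in cyclic order, $E_0$, $E_2$ and $E_{n+1}$. Divide the three tips between them into the sides
\[
E_1;\qquad E_3,\dots,E_n;\qquad E_{n+2},\dots,E_{2n-1}.
\]
Since $n\geqslant3$, none of these lists is empty. In every opposite pair, one side lies in the tip of a leg and the other side is disjoint from that leg. Hence every crossing traverses a leg, and $\tau\equiv1$ is admissible. Letting $\varepsilon\to0$ completes the proof. \qed

\section{A Band of Shortest Crossings}\label{BandSection}

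We construct two functions on $P$. The function $u$ will measure length along the band from $E_n$ to $E_0$, and $v$ will label the curves of the band.

\subsection{Inside the Disc}
Write $c=\cos s$ and $r=\sin s$. For $0\leqslant s<\pi/2$ and $\psi\in\R$, let $\alpha=\alpha(s,\psi)$ be the continuous argument of $\cos\psi+ic\sin\psi$ that vanishes at $\psi=0$. Put
\[
D=\cos^2\psi+c^2\sin^2\psi=1-r^2\sin^2\psi=c^2+r^2\cos^2\psi
\]
and
\begin{equation}\label{Phi}
\Phi_s(\psi)=\frac{(n-2)\,\alpha+2\psi}{n},\qquad\text{so that}\qquad n\,\Phi_s'(\psi)=2+(n-2)\frac cD\geqslant2 .
\end{equation}
Thus $\Phi_s$ is an odd increasing diffeomorphism of $\R$, and $\Phi_s(\psi+\pi)=\Phi_s(\psi)+\pi$. We define $\psi=\psi(s,\phi)$ by the equation $\Phi_s(\psi)=\phi$. Then $z\mapsto re^{i\psi}$ is a diffeomorphism of $\D\setminus\{0\}$ onto itself. Set
\begin{equation}\label{uv}
\sigma=\arctan(\tan s\cos\psi),\qquad u=(n-2)\,\sigma+2r\cos\psi,\qquad v=r\sin\psi .
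\end{equation}
Both $u$ and $v$ are odd functions of $z$ and tend to $0$ at the origin.

The forms $\omega_1=(n-2+2c)\,ds$ and $\omega_2=nr\,d\phi$ are a positive orthonormal coframe for $g$. Let $*$ be the Hodge star, so that $*\omega_1=\omega_2$ and $*\omega_2=-\omega_1$.

\begin{lemma}\label{Differentials}
In $\D\setminus\{0\}$ we have
\[
du=\cos\psi\;\omega_1-\sin\psi\;\omega_2,\qquad *du=n\,\Phi_s'(\psi)\,dv .
\]
\end{lemma}

\begin{proof}
We compute in the coordinates $(s,\psi)$, where $\omega_2=(n-2)\,r\,d\alpha+2r\,d\psi$ and
\[
d\alpha=\frac{c\,d\psi-r\sin\psi\cos\psi\,ds}{D},\qquad
d\sigma=\frac{\cos\psi\,ds-rc\sin\psi\,d\psi}{D}.
\]
It follows that
\[
d\sigma=\cos\psi\,ds-r\sin\psi\,d\alpha,\qquad d(r\cos\psi)=c\cos\psi\,ds-r\sin\psi\,d\psi .
\]
Adding these with the factors $n-2$ and $2$ gives the first formula. Similarly,
\[
\sin\psi\,ds+r\cos\psi\,d\alpha=\frac cD\,dv,\qquad c\sin\psi\,ds+r\cos\psi\,d\psi=dv .
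\]
With the same factors the left sides add up to $\sin\psi\,\omega_1+\cos\psi\,\omega_2=*du$. Now \eqref{Phi} gives the second formula.
\end{proof}

\subsection{Outside the Disc}
By Lemma \ref{Differentials}, $u$ and $v$ are Lipschitz in $\D$. Let us find their boundary values. As $s\to\pi/2$, we have $\alpha\to0$ locally uniformly for $|\psi|<\pi/2$, whereas $\Phi_s(\pi/2)=\pi/2$ for all $s$. By monotonicity,
\[
\psi(s,\phi)\longrightarrow\min\{n\phi/2,\ \pi/2\}\qquad\text{uniformly for }0\leqslant\phi\leqslant\pi/2 .
\]
The other values of $\phi$ are covered by the symmetries $\psi(s,-\phi)=-\psi(s,\phi)$ and $\psi(s,\pi-\phi)=\pi-\psi(s,\phi)$. Moreover, $u=0$ at $\phi=\pi/2$, and $\partial u/\partial\phi=-nr\sin\psi$. Integrating, we see that the boundary values of $u$ and $v$ agree with those of the following functions, defined for $|z|\geqslant1$:
\begin{equation}\label{Outside}
(u,v)=\begin{cases}
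\big(\tfrac{(n-2)\pi}{2}+\re Z,\ \ \tfrac12\im Z\big) & \text{if } |\phi|\leqslant\frac\pi n,\\[4pt]
\big(n(\tfrac\pi2-\phi),\ \ 1\big) & \text{if } \frac\pi n<\phi<\pi-\frac\pi n .
\end{cases}
\end{equation}
Here $Z=2z^{n/2}$ is the principal branch. In the two remaining sectors we define $u$ and $v$ by oddness.

The function $u$ is now continuous on $\C$. The function $v$ is continuous on $P$, because the rays that separate the sectors leave $P$ at the unit circle. In the two sectors of \eqref{Outside} we have, respectively,
\begin{equation}\label{OutsideNorms}
|du|_g=1,\quad *du=2\,dv\qquad\text{and}\qquad |du|_g=|z|^{-n/2},\quad dv=0 .
\end{equation}

\begin{lemma}\label{Band}
Every crossing from $E_n$ to $E_0$ has $g$-length at least $L$. For $-1<b<1$, the set $\gamma_b=\{z\in P: v(z)=b\}$ is such a crossing. It is tangent to $\nabla u$ and has length exactly $L$.
\end{lemma}

\begin{proof}
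The continuous function $u$ is smooth off the origin, the unit circle and four rays, and it satisfies $|\nabla u|\leqslant\rho$. Since $\rho$ is continuous, $u$ is $1$-Lipschitz with respect to $g$. On $E_0$ we have $\re Z=2$, so $u=L/2$. By oddness $u=-L/2$ on $E_n$. This proves the first claim.

In the coordinate $re^{i\psi}$, the set $\gamma_b\cap\D$ is the horizontal chord at height $b$. At its right end $\psi\to\arcsin b$ and $\alpha\to0$, so $Z\to2e^{i\arcsin b}$. From there $\gamma_b$ follows the segment $\im Z=2b$ to the point $Z=2+2bi$ of $E_0$. For $b=0$ this segment is a point. By oddness, the left end continues in the same way to $E_n$.

Along the whole curve, except at finitely many points, $|du|_g=1$ and $dv$ is a positive multiple of $*du$. Hence $\gamma_b$ is tangent to $\nabla u$, and $u$ is its arc length parameter.
\end{proof}

\section{Two Sum Rules}\label{SumSection}

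Rotation produces the other bands. For $k\in\Z$ put
\[
u_k(z)=u(e^{-k\pi i/n}z),\qquad v_k(z)=v(e^{-k\pi i/n}z),\qquad \gamma_{k,b}=e^{k\pi i/n}\gamma_b .
\]
Let $a_k=|dv_k|_g$ be the density of the $k$-th band. Where $a_k\neq0$, let $e^{i\theta_k}$ be the Euclidean direction of $\nabla u_k$. The quantities $a_k$ and $a_ke^{2i\theta_k}$ are even in $z$ and depend only on $k$ modulo $n$. Unless stated otherwise, sums run over $k=0,\dots,n-1$.

By \eqref{Phi}, Lemma \ref{Differentials} and \eqref{OutsideNorms},
\begin{equation}\label{Half}
0\leqslant a_k\leqslant\tfrac12 .
\end{equation}
Since $|\nabla v_k|=a_k\rho$, the coarea formula gives, for every Borel function $f\geqslant0$,
\begin{equation}\label{Coarea}
\int_{-1}^1\Big(\int_{\gamma_{k,b}}f\,|dz|\Big)db=\int_Pf\,a_k\,\rho\;dx\,dy .
\end{equation}
Write $dA=\rho^2dx\,dy$. The choice $f=\rho$ yields
\begin{equation}\label{Mass}
\int_Pa_k\,dA=2L .
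\end{equation}

\begin{lemma}[Sum Rules]\label{SumRules}
Almost everywhere in $P$,
\[
\sum_ka_k=1\qquad\text{and}\qquad\sum_ka_k\,e^{2i\theta_k}=0 .
\]
\end{lemma}

\begin{proof}
In the corner $0<\phi<\pi/n$ we have $v_0=\frac12\im Z$ and $v_1=-\frac12\re Z$, while $v_2,\dots,v_{n-1}$ are constant. So there are two orthogonal bands of density $\frac12$, and both identities hold. The other corners follow by rotation.

Now fix a point of $\D\setminus\{0\}$. Put $\psi_k=\psi(s,\phi-k\pi/n)$ and $\zeta_k=e^{2i\psi_k}$. By Lemma \ref{Differentials},
\[
a_k=\frac1{n\,\Phi_s'(\psi_k)},\qquad \theta_k=\phi-\psi_k .
\]
For $\zeta=e^{2i\psi}$ the definition of $\alpha$ reads
\[
e^{2i\alpha}=\frac{\cos\psi+ic\sin\psi}{\cos\psi-ic\sin\psi}=\frac{\zeta+w}{1+w\zeta},\qquad\text{where }\ w=\frac{1-c}{1+c}\in(0,1).
\]
Therefore $e^{2in\Phi_s(\psi)}=B(\zeta)$, where $B$ is the Blaschke product of degree $n$
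\[
B(\zeta)=\zeta^2\Big(\frac{\zeta+w}{1+w\zeta}\Big)^{n-2}.
\]
The points $\zeta_0,\dots,\zeta_{n-1}$ are distinct and solve $B(\zeta)=\lambda$ with $\lambda=e^{2in\phi}$. Hence they are all the solutions. On the unit circle $\zeta B'/B=n\Phi_s'$, and so $B'(\zeta_k)=\lambda/(a_k\zeta_k)$. It follows that
\begin{equation}\label{PartialFractions}
\frac{\lambda}{\lambda-B(\zeta)}=\sum_k\frac{a_k}{1-\overline{\zeta_k}\,\zeta}\,,
\end{equation}
since both sides have the same simple poles and residues and vanish at infinity. The left side is $1+O(\zeta^2)$ at the origin. Comparing Taylor coefficients, we obtain $\sum a_k=1$ and $\sum a_k\overline{\zeta_k}=0$. It remains to note that $e^{2i\theta_k}=e^{2i\phi}\,\overline{\zeta_k}$.
\end{proof}

\section{Proof of Theorem \ref{Regular} and Corollary \ref{Shape}}\label{RegularSection}

\subsection{Proof of Theorem \ref{Regular}}
Lemma \ref{Band} and rotational symmetry show that $\rho/L$ is admissible. By \eqref{Mass} and the first sum rule, $\int_PdA=2nL$. Thus $\area(\rho/L)=2n/L$.

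Let $\tau$ be admissible. We may assume that its area is finite. Apply \eqref{Coarea} to $f=\tau$ and sum over $k$, to get $\int_P\tau\rho\,dx\,dy\geqslant2n$. Consequently,
\[
\int_P\Big(\tau-\frac\rho L\Big)^2dx\,dy=\area(\tau)-\frac2L\int_P\tau\rho\,dx\,dy+\frac{2n}L\leqslant\area(\tau)-\frac{2n}{L}.
\]
This is \eqref{MainInequality}. \qed

\subsection{Proof of Corollary \ref{Shape}}
We have $|v_k|<1$ in $\D$, so every point of $\D$ lies on a curve of each band. Write \eqref{Cap} as $d\ell^2+f^2d\phi^2$ with $f=n\sin s$. Then
\[
\frac{df}{d\ell}=\frac{nc}{n-2+2c},\qquad K=-\frac1f\frac{d^2f}{d\ell^2}=\frac{n-2}{(n-2+2c)^3}>0 .
\]
Since $df/d\ell$ decreases from $1$ to $0$, the total curvature is $2\pi$. This proves (a).

By \eqref{OutsideNorms}, $|du|_g<1$ in every corner that is not adjacent to $E_0$ or $E_n$. A crossing from $E_n$ to $E_0$ that meets such a corner is therefore longer than $L$. This proves (b).

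Part (c) follows from \eqref{Cap}, because $n/L\to1/\pi$ and the corners have total $g$-area $2n(4-\pi)$. \qed

\section{Bands with Unequal Weights}

For $h=(h_0,\dots,h_{n-1})\in\R^n$ we introduce two functions on $P$ and a quadratic form:
\begin{equation}\label{Form}
m=\sum_kh_ka_k,\qquad q=\sum_kh_ka_k\,e^{2i\theta_k},\qquad \Q(h)=\int_P\Big(m^2-\frac12|q|^2\Big)dA .
\end{equation}
For positive weights, $m\,\bar q\,\rho^2dz^2$ is a constant multiple of the Hopf differential of the energy $\int\big(\sum h_k|\nabla v_k|\big)^2dx\,dy$. The second sum rule says that it vanishes when the weights are equal. When it does not vanish, a change of variables lowers the energy. The term $-\frac12|q|^2$ records this gain.

\subsection{A Change of Variables}
Let all $h_k$ be positive. Then $m>0$ and $|q|\leqslant m$ almost everywhere, so
\[
\mu_h=-\frac{q}{2m}\qquad\text{satisfies}\qquad|\mu_h|\leqslant\frac12 .
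\]
We use the measurable Riemann mapping theorem in the following form \cite[Ch.~5]{AIM}. There is a unique homeomorphism $F_h:P\to\overline\D$ that is quasiconformal in the interior with Beltrami coefficient $\mu_h$, and that satisfies $F_h(0)=0$ and $F_h(V_0)=1$. Moreover, if coefficients bounded by $\frac12$ converge almost everywhere, then the normalized maps converge uniformly. In particular, $F_h$ depends continuously on $h$.

Since $\mu_h$ is even, $F_h(-z)$ is a rotation of $F_h(z)$. This rotation has order two, so $F_h$ is odd.

\begin{lemma}[Length-Area Inequality]\label{LengthArea}
Let $\tau$ be admissible for a $2n$-gon $\overline\D$ with sides $I_k$, and let $F$ be $F_h$ followed by a rotation. Let $S\subset\{0,\dots,n-1\}$ be such that $F(E_k)\subset I_k$ and $F(E_{k+n})\subset I_{k+n}$ for all $k\in S$. Then
\[
4\Big(\sum_{k\in S}h_k\Big)^2\leqslant\area(\tau)\;\Q(h).
\]
\end{lemma}

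\begin{proof}
The map $F$ belongs to $W^{1,2}$. By Fuglede's theorem \cite{Fug}, it is locally absolutely continuous and obeys the chain rule along all curves outside a family of zero modulus. By \eqref{Coarea} and the boundedness of $a_k\rho$, such a family contains $\gamma_{k,b}$ only for a null set of parameters $b$.

Thus, for $k\in S$ and almost every $b$, the curve $F(\gamma_{k,b})$ is a crossing. Along $\gamma_{k,b}$ the map $F$ stretches Euclidean length by the factor
\[
|F_z|\,\big|1+\mu_he^{-2i\theta_k}\big|=\sqrt{J_F}\;\Lambda_k,\qquad\text{where }\ \Lambda_k=\frac{|1+\mu_he^{-2i\theta_k}|}{\sqrt{1-|\mu_h|^2}} .
\]
Admissibility and \eqref{Coarea} now give
\[
2\sum_{k\in S}h_k\leqslant\int_P(\tau\circ F)\sqrt{J_F}\;\Big(\sum_kh_ka_k\Lambda_k\Big)\rho\;dx\,dy .
\]
Here we have added the nonnegative terms with $k\notin S$. By the Cauchy--Schwarz inequality and a change of variables, the square of the right side is at most
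\[
\area(\tau)\int_P\Big(\sum_kh_ka_k\Lambda_k\Big)^2dA .
\]
Put $t=|q|^2/m^2\in[0,1]$, so that $|\mu_h|^2=t/4$. Pointwise we have
\[
\begin{split}
\Big(\sum_kh_ka_k\Lambda_k\Big)^2&\leqslant m\sum_kh_ka_k\Lambda_k^2
=m\;\frac{m(1+|\mu_h|^2)+2\re(\mu_h\bar q)}{1-|\mu_h|^2}\\
&=m^2\,\frac{1-3t/4}{1-t/4}\leqslant m^2\Big(1-\frac t2\Big)=m^2-\frac12|q|^2 .
\end{split}
\]
Integration completes the proof.
\end{proof}

\subsection{The Quadratic Form}

\begin{lemma}\label{Concavity}
Let $n=3$ or $n=4$. If $\sum h_k=1$, then $\Q(h)\leqslant2L/n$. Equality holds only when all $h_k$ equal $1/n$.
\end{lemma}

\begin{proof}
The matrix of $\Q$ has entries
\[
M_{jk}=\int_Pa_ja_k\Big(1-\frac12\cos2(\theta_j-\theta_k)\Big)dA .
\]
It is symmetric, and it is circulant by rotational symmetry. By Lemma \ref{SumRules} and \eqref{Mass}, each row sums to $2L$. So $(1,\dots,1)$ is an eigenvector with eigenvalue $2L$, and it suffices to show that all other eigenvalues are negative.

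\medskip
\noindent\textbf{Case 1.} \textit{The hexagon.} By \eqref{Half} and \eqref{Mass}, $M_{00}=\frac12\int a_0^2\,dA\leqslant L/2$. The two remaining eigenvalues are equal to
\[
M_{00}-M_{01}=\tfrac12\,(3M_{00}-2L)\leqslant-L/4 .
\]

\noindent\textbf{Case 2.} \textit{The octagon.} Now $B=C^2$, where $C(\zeta)=\zeta(\zeta+w)/(1+w\zeta)$. The points $\zeta_0,\zeta_2$ are the two solutions of $C(\zeta)=e^{4i\phi}$. As in \eqref{PartialFractions},
\[
\frac{e^{4i\phi}}{e^{4i\phi}-C(\zeta)}=\frac{2a_0}{1-\overline{\zeta_0}\,\zeta}+\frac{2a_2}{1-\overline{\zeta_2}\,\zeta}\,.
\]
Since $C(0)=0$ and $C'(0)=w$, we obtain
\begin{equation}\label{Pair}
a_0+a_2=\frac12,\qquad\big|a_0e^{2i\theta_0}+a_2e^{2i\theta_2}\big|=\frac w2 .
\end{equation}
Each corner meets exactly one of these two bands. Hence \eqref{Pair} holds almost everywhere in $P$, once we put $w=1$ in the corners.

The remaining eigenvectors are $(1,-1,1,-1)$, $(1,0,-1,0)$ and $(0,1,0,-1)$. The last two have the same eigenvalue. For the first, \eqref{Pair} and the sum rules give $m=0$ and $|q|=w$, so $\Q<0$.

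For the second, $m=a_0-a_2$, and $|m|\leqslant w/2$ by \eqref{Pair} and the triangle inequality. The parallelogram law gives
\[
|q|^2=2(a_0^2+a_2^2)-\frac{w^2}4=\frac14+m^2-\frac{w^2}4 .
\]
Therefore $m^2-\frac12|q|^2\leqslant\frac18(2w^2-1)$. As $\int_PdA=8L$, we get $\Q\leqslant\frac14\int_Pw^2dA-L$. Finally,
\[
\int_Pw^2\,dA=16\pi\int_0^1\frac{(1-c)^2}{1+c}\,dc+8(4-\pi)\leqslant32-\frac{8\pi}3<24,
\]
while $L=2\pi+4>6$. So this eigenvalue is negative as well.
\end{proof}

\section{Proof of Theorem \ref{Central}}

Let $n\in\{3,4\}$. We may assume that $\area(\tau)<\infty$, and that the polygon is $\overline\D$ with vertices $e^{i\beta_k}$, where $(\beta_k)_{k\in\Z}$ is strictly increasing and $\beta_{k+n}=\beta_k+\pi$. The side $I_k$ corresponds to $[\beta_{k-1},\beta_k]$.

In the same way, write $F_h(V_k)=e^{i\chi_k(h)}$ with $\chi_0=0$. The $\chi_k$ increase with $k$ and are continuous in $h$. Since $F_h$ is odd, $\chi_{k+n}=\chi_k+\pi$.

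\subsection{Choice of the Weights}
We cannot expect $F_h$ to match all the vertices. It will be enough to have $F(E_k)\subset I_k$ for those bands whose weight is not negligible.

Fix $0<\varepsilon<1/n$, and let $\Sigma=\{x\in\R^n:x_k\geqslant0,\ \sum x_k=1\}$. Given $x\in\Sigma$, put $h_k=x_k+\varepsilon$. Extend $x_k$ periodically to $k\in\Z$, and define $t_k$ by $t_0=0$ and $t_k-t_{k-1}=x_k$. With $\eta(t)=\max\{\varepsilon-|t|,0\}$, form the averages
\[
\overline\chi_k(x)=\frac{\sum_{j\in\Z}\eta(t_j-t_k)\,\chi_j(h)}{\sum_{j\in\Z}\eta(t_j-t_k)}\,.
\]
Only the terms with $|j-k|<n$ contribute, and the denominator is at least $\varepsilon$. So $\overline\chi_k$ is continuous on $\Sigma$, and $\overline\chi_{k+n}=\overline\chi_k+\pi$.

Consider the map $T$ with components $T_k=(\overline\chi_k-\overline\chi_{k-1})/\pi$. It takes $\Sigma$ into the hyperplane spanned by $\Sigma$. If $x_k=0$, then $t_k=t_{k-1}$, and hence $T_k(x)=0$. Thus on $\partial\Sigma$ the straight-line homotopy from $T$ to the identity avoids the interior of $\Sigma$. By the homotopy invariance of the Brouwer degree, $T$ attains every interior point of $\Sigma$.

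Choose $x$ with $T_k(x)=(\beta_k-\beta_{k-1})/\pi$ for all $k$, and denote the corresponding weights by $h^\varepsilon$. Then $\beta_k=\overline\chi_k+\beta$ for some constant $\beta$. Put
\[
F=e^{i\beta}F_{h^\varepsilon},\qquad S=\{k:\ 0\leqslant k<n,\ x_k\geqslant\varepsilon\}.
\]
If $k\in S$, then only indices $j\geqslant k$ contribute to $\overline\chi_k$, and only indices $j\leqslant k-1$ contribute to $\overline\chi_{k-1}$. Therefore
\[
\overline\chi_{k-1}\leqslant\chi_{k-1}<\chi_k\leqslant\overline\chi_k .
\]
This says that $F(E_k)\subset I_k$. By oddness, $F(E_{k+n})\subset I_{k+n}$ as well.

\subsection{The Inequality}
Since $\sum_{k\in S}h_k^\varepsilon\geqslant1-n\varepsilon$, Lemma \ref{LengthArea} yields
\[
4(1-n\varepsilon)^2\leqslant\area(\tau)\,\Q(h^\varepsilon).
\]
Along a suitable sequence $\varepsilon\to0$, the weights $h^\varepsilon$ converge to some $h^0\in\Sigma$. By Lemma \ref{Concavity},
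\begin{equation}\label{Chain}
4\leqslant\area(\tau)\,\Q(h^0)\leqslant\area(\tau)\,\frac{2L}n .
\end{equation}
Hence $\area(\tau)\geqslant2n/L$, which is the asserted bound.

\subsection{The Case of Equality}
Suppose that $\area(\tau)=2n/L$. Then \eqref{Chain} and Lemma \ref{Concavity} force $h^0=(1/n,\dots,1/n)$. For small $\varepsilon$ in our sequence every index belongs to $S$, and so $F(E_k)=I_k$ for all $k$. It follows that
\[
\beta_k-\beta_{k-1}=\chi_k(h^\varepsilon)-\chi_{k-1}(h^\varepsilon)\longrightarrow\chi_k(h^0)-\chi_{k-1}(h^0).
\]
By the second sum rule $\mu_{h^0}=0$. Thus $F_{h^0}$ is conformal, and the limit equals $\pi/n$. The polygon is therefore regular, and Theorem \ref{Regular} identifies $\tau$. The converse is also contained in Theorem \ref{Regular}. \qed

\section{Eight Hexagons in Genus Three}

This section proves Theorem \ref{Closed}. Throughout, $n=3$ and $L=\pi+4$.

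\subsection{The Surface}
Take eight copies $P\times\{\delta\}$, indexed by $\delta=(\delta_0,\delta_1,\delta_2)\in\{0,1\}^3$. Whenever $\delta$ and $\delta'$ differ only in the $k$-th place, glue $(z,\delta)$ to $(z,\delta')$ for all $z\in E_k\cup E_{k+3}$. Reverse the orientation of the copies with $\delta_0+\delta_1+\delta_2$ odd. Four right angles meet at each vertex. We obtain a closed Riemann surface $X$ of Euler characteristic $12-24+8=-4$. It carries the continuous conformal metric $g$, of area $48L$.

The map $z\mapsto-z$ defines a holomorphic involution of $X$, whose fixed points are the eight centres. The quotient consists of eight conformally equilateral triangles, glued by reflections into an octahedron. Thus $X$ is the double cover of the sphere branched at the vertices of an inscribed cube. This is the curve $y^2=x^8+14x^4+1$.

Define $U_k:X\to\R/2L\Z$ by $U_k=u_k$ where $\delta_k=0$, and $U_k=L-u_k$ where $\delta_k=1$. These three maps are well defined and $1$-Lipschitz. Two adjacent copies of $\gamma_{k,b}$ form a loop of length $2L$ along which $U_k$ winds once, so this loop is noncontractible. We obtain twelve bands of such loops.

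\subsection{The Systole}

\begin{lemma}\label{Systole}
Every noncontractible loop in $X$ has $g$-length at least $2L$.
\end{lemma}

\begin{proof}
This is clear if some $U_k$ winds along the loop. Suppose, then, that all three winding numbers vanish and that the length is less than $2L$.

By \eqref{Radial} and \eqref{Density}, $g\geqslant|dZ|^2$ on all of $P$. The metric $g_0=\frac1{16}|dZ|^2$ on $X$ is flat, with cone angle $3\pi$ at the eight centres. The radii from the centres to the midpoints of the sides cut $(X,g_0)$ into twelve unit squares, whose corners are the centres.

Take a $g_0$-shortest loop in the given free homotopy class. If it misses the cone points, translate it until it meets one. It is then a cycle of saddle connections without backtracking, of total length less than $L/2<3.58$. A saddle connection has length $\sqrt{i^2+j^2}$ with $i,j$ coprime. So only the lengths $1$, $\sqrt2$, $\sqrt5$ and $\sqrt{10}$ can occur.

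For a path between centres, call the increment of $(U_0,U_1,U_2)/L$ its \textit{displacement}. This is a vector in $\Z^3$, and our cycle has displacement zero. The following facts are read off from the gluing.
\begin{itemize}
\item The six edges issuing from a centre have as displacements the six unit coordinate vectors, each occurring once.
\item Opposite sides of a square have equal displacements, and adjacent sides have orthogonal ones. Hence the six diagonals issuing from a centre have distinct displacements, of norm $\sqrt2$.
\item For $i\geqslant1$, a saddle connection of length $\sqrt{i^2+1}$ is the diagonal of a row of $i$ squares. Its displacement is a sum $d+d_1+\dots+d_i$ of unit vectors with every $d_j$ orthogonal to $d$, and so it is not zero. For $i=2$ the first fact gives $d_1+d_2\neq0$, so the displacement is not a unit vector.
\end{itemize}
In particular, the cycle cannot consist of a single saddle connection. The other combinations of total length below $3.58$ are
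\[
(1,1),\quad(\sqrt2,\sqrt2),\quad(1,\sqrt2),\quad(1,\sqrt5),\quad(1,1,1),\quad(1,1,\sqrt2).
\]
In the first two the cycle backtracks. In the next three the displacements cannot cancel. In the last, the two edges must be sides of the square that contains the diagonal, so the cycle is contractible. Each case is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Closed}}
By Lemma \ref{Systole}, the metric $g$ has systole $2L$. Its area divided by the square of its systole is $48L/(2L)^2=12/(\pi+4)$.

Let $f^2g$ be any conformal metric of finite positive area on $X$. If its systole is zero, there is nothing to prove. Otherwise, apply \eqref{Coarea} and the first sum rule in each hexagon. The twelve bands of loops give $\int_Xf\,dA\geqslant24\sys(f^2g)$. In particular the systole is finite, and we may scale it to be $2L$. Then $\int_Xf\,dA\geqslant48L=\int_XdA$, and hence
\[
\int_Xf^2\,dA\geqslant48L+\int_X(f-1)^2\,dA .
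\]
This proves both the inequality and the uniqueness of the extremal metric. \qed

\end{document}
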